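\documentclass[10pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bP}{\overline{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}[2]{D(#1\,\|\,#2)}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title{Spectral Independence of Alternating Paths\\ and Applications to Sampling Matchings in Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}

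\begin{document}
\maketitle

\begin{abstract}
The hardcore model on a line graph, also called the monomer-dimer model, loses spectral independence as the fugacity grows. We show that spectral independence is restored, with constant $1$ for every graph and all weights, when single edges are replaced by the alternating paths that a random matching forms with an independent copy. Using an entropy version of this phenomenon, we prove that a Markov chain which trades alternating paths with samples at a slightly smaller fugacity mixes in polylogarithmically many steps.

As an application, we sample and approximately count matchings of any $n$-vertex graph with polynomially bounded weights in parallel time $O(\log^7 n)$, using $n^{O(\log n)}$ processors. The same holds for perfect matchings in every graph covered by the theorem of Jerrum and Sinclair \cite{JS89}. For these graphs this answers, with quasi-polynomially many processors, the long-standing question of whether random perfect matchings can be generated in polylogarithmic time \cite{MVV87,Ten95}. For every bipartite graph we obtain a non-uniform sampler of polylogarithmic depth.
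\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph with $n$ vertices, at least one edge, and edge weights $w_e>0$. For a set $M$ of edges write $w(M)=\prod_{e\in M}w_e$. The \emph{monomer-dimer distribution} $\mu=\mu_w$ gives each matching $M$ probability proportional to $w(M)$. It is the hardcore distribution on the line graph of $G$. We call an unmatched vertex a \emph{hole}. Our results rest on two definitions.

\begin{definition}[Colored Path]
A \emph{colored path} $P$ is an undirected simple path in $G$, possibly a single vertex, whose edges are colored alternately red and blue. Let $R(P)$ and $B(P)$ be its sets of red and blue edges, and let $\bP$ be the same path with the colors exchanged. Let $a(P)$ and $b(P)$ count the vertices of $P$ missed by $R(P)$ and by $B(P)$ respectively, so that $a(P)+b(P)=2$.

A matching $M$ \emph{fits} $P$ if the edges of $M$ that meet $V(P)$ are exactly those of $R(P)$. For a distribution $\nu$ on matchings we write $\nu[P]=\Pr_{M\sim\nu}[M\text{ fits }P]$.
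\end{definition}

Superimpose a red matching $M$ and a blue matching $M'$. The components are doubled edges, even cycles, and colored paths. Let $\cP(M,M')$ be the set of these paths. Then $P\in\cP(M,M')$ if and only if $M$ fits $P$ and $M'$ fits $\bP$. For independent samples from $\mu$, this has probability $\mu[P]\mu[\bP]$.

\begin{definition}[Spectral Independence Along Paths]\label{def:si}
We call $\mu$ \emph{$\eta$-spectrally independent along paths} if every real function $f$ on matchings satisfies
\[
\sum_P \mu[P]\,\mu[\bP]\,\big(\E_\mu[f\mid M\text{ fits }P]-\E_\mu f\big)^2\le \eta\Var_\mu(f).
\]
\end{definition}

No bound of this kind holds for single edges. On an even cycle with very large equal weights, $\mu$ is nearly uniform on two perfect matchings, and the influence matrix of Anari, Liu and Oveis Gharan \cite{ALO20} has an eigenvalue close to $n-1$. Paths behave much better.

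\begin{theorem}\label{thm:si}
Every monomer-dimer distribution is $1$-spectrally independent along paths.
\end{theorem}

This suggests a Markov chain that updates whole paths. Fix $0<\delta<1$. From a matching $M$, the \emph{exchange dynamics} draws an independent \emph{guide} $M'\sim\mu_{w/(1+\delta)}$, and makes one of the following moves, each with probability $1/2$.
\begin{enumerate}
\item \textsc{Refresh}. Select each $P\in\cP(M,M')$ independently with probability $1-(1+\delta)^{-b(P)/2}$. Move to the matching that agrees with $M$ on the selected paths and with $M'$ elsewhere.
\item \textsc{Swap}. Select each $P\in\cP(M,M')$ independently with probability $1-(1-\delta)^{a(P)/2}(1+\delta)^{-b(P)/2}$. Move to the matching that agrees with $M'$ on the selected paths and with $M$ elsewhere.
\end{enumerate}
Throughout the paper $N\ge\max\{n,16\}$ is a size parameter, and
\begin{equation}\label{eq:params}
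\kappa=4\sqrt{\log N},\qquad \delta_0=\frac{\log\kappa}{1000\log N}.
\end{equation}

\begin{theorem}[Main]\label{thm:main}
Let $0<\delta\le\delta_0$. For every graph and all weights, $\mu$ is stationary for the exchange dynamics. From any initial matching, and for every integer $k\ge1$, the chain is within total variation distance $2^{-k}$ of $\mu$ after
\[
k\cdot\left\lceil 64\log N\cdot\log\Big(100\log\frac1{\mu_{\min}}\Big)\right\rceil
\]
steps, where $\mu_{\min}=\min_M\mu(M)$.
\end{theorem}

The important feature is that $\delta$ may exceed a constant multiple of $1/\log N$. At this distance the law of the guide can be almost singular with respect to $\mu$, so importance sampling is of no use. Yet polylogarithmically many guides, drawn simultaneously, are enough to produce a sample from $\mu$.

\subsection{Application to Sampling Matchings in Parallel}

Jerrum and Sinclair \cite{JS89} showed how to sample from $\mu_w$ in time polynomial in $n$ and the largest weight. They deduced that perfect matchings can be sampled whenever near-perfect matchings outnumber them by at most a polynomial factor. Their chain changes at most two edges per step.

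Mulmuley, Vazirani and Vazirani \cite{MVV87} found \emph{some} perfect matching in randomized polylogarithmic parallel time, and it has been asked since then whether a \emph{random} one can be found as quickly. Teng \cite{Ten95} proved that natural ways of simulating the Jerrum--Sinclair algorithm are $\mathsf P$-complete, and conjectured that the sampling problem has no $\mathsf{RNC}$ algorithm. By applying Theorem~\ref{thm:main} recursively along a ladder of fugacities, we reach polylogarithmic time. The model of computation is a randomized PRAM.

\begin{theorem}\label{thm:parallel}
There is a randomized parallel algorithm with the following guarantee. Suppose the weights are rationals of at most $N$ bits with $w_e\le N$, and let $1/N\le\epsilon<1$. In time $O(\log^7N)$, with $N^{O(\log N)}$ processors, it outputs
\begin{enumerate}
\item a matching whose law is within total variation distance $\epsilon$ of $\mu_w$, and
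\item a number that is within a factor $1\pm\epsilon$ of $\sum_M w(M)$ with probability at least $3/4$.
\end{enumerate}
\end{theorem}

Let $m_j$ be the number of matchings of $G$ with $j$ edges.

\begin{corollary}\label{cor:perfect}
If $G$ has a perfect matching and $m_{n/2-1}\le N\,m_{n/2}$, then its perfect matchings can be sampled and counted with the guarantees and resources of Theorem~\ref{thm:parallel}.
\end{corollary}

The hypothesis holds with $N=n^{O(1)}$ for graphs of minimum degree at least $n/2$, and for balanced bipartite graphs of minimum degree at least $n/4$ \cite{JS89}. It also holds for periodic cubic lattices of even side in any dimension \cite{KRS96}. For bipartite graphs it can be dropped if the circuit may depend on the graph.

\begin{corollary}\label{cor:circuit}
For every bipartite graph with a perfect matching there is a Boolean circuit of size $N^{O(\log N)}$ and depth $\log^{O(1)}N$ whose output on uniformly random bits is within total variation distance $1/N$ of a uniformly random perfect matching.
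\end{corollary}

\begin{remark}
The number of processors is quasi-polynomial, so we place these problems in quasi-$\mathsf{RNC}$ and not in $\mathsf{RNC}$. The circuit in Corollary~\ref{cor:circuit} uses one scaling factor per vertex, and we do not know how to compute these factors in polylogarithmic time.
\end{remark}

\subsection{Related Works}

Spectral independence was introduced in \cite{ALO20} to analyze the hardcore model up to the uniqueness threshold. For matchings it gives optimal mixing of the Glauber dynamics when the degree and the fugacity $\lambda$ are bounded \cite{CLV21}. Bounds that depend only on $\lambda$ were found recently \cite{CCZ26}. Correlation decay gives deterministic counting for bounded degree and fugacity \cite{BGKNT07}, and Yin and Zhang \cite{YZ26} handle all graphs in time $n^{O(\lceil\lambda\rceil\log^2(n/\epsilon))}$. These results concern fixed or slowly growing $\lambda$, while perfect matchings call for polynomially large $\lambda$. The set of holes is spectrally independent at every fugacity \cite{AASV21}, but the resulting sampler needs an oracle for counting perfect matchings. Sequential approximation schemes for perfect matchings are known for all bipartite graphs \cite{JSV04,CVY26}, and one has been announced for all graphs \cite{OAI26}.

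Polylogarithmic-time samplers are known for spin systems with a bounded Dobrushin matrix \cite{LY22}, for arborescences \cite{AHSS21}, and for determinantal point processes \cite{AHLVXY23}. Given a counting oracle, arbitrary distributions on a product space can be sampled in a sublinear but polynomial number of rounds \cite{AGR24}. For matchings with polynomially large weights, we know of no earlier algorithm for sampling or counting in polylogarithmic time, even with quasi-polynomially many processors.

Several of our ingredients have a history. Exchanging clusters between replicas at different temperatures goes back to Swendsen and Wang \cite{SW86}. Recombination of matchings was studied by Rabinovich, Sinclair and Wigderson \cite{RSW92}, and the entropy decay of recombination by Caputo and Sinclair \cite{CS18}. Measuring the entropy exposed by a random partial observation is the viewpoint of entropic independence \cite{AJKPV22} and of localization schemes \cite{CE22}. Reducing to a smaller fugacity is the idea behind the field dynamics \cite{CFYZ21}. Lemma~\ref{lem:cd} is a form of the Christoffel--Darboux identity for matching polynomials \cite{HL72,God93}.

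\subsection{Relation to the Usual Definition of Spectral Independence}

For a random vector $X$ of nonconstant bits, the condition $\lambda_{\max}(\Psi)\le\eta$ of \cite{ALO20} is equivalent to $\sum_i\Var(\E[f\mid X_i])\le(1+\eta)\Var(f)$ for all $f$. It says that no information is stored redundantly in many coordinates. Definition~\ref{def:si} says the same about observations of another kind: an independent matching is used to follow an alternating path, and we read $M$ along it. One such observation may contain a constant fraction of the edges of $M$.

\subsection{Proof Overview}

A variance bound alone does not give polylogarithmic mixing, since $\log(1/\mu_{\min})$ is polynomial in $n$. We therefore work with relative entropy. Let $K$ be the transition matrix of the exchange dynamics.

\begin{theorem}[Entropy Contraction]\label{thm:contraction}
If $0<\delta\le\delta_0$, then $\mu K=\mu$, and every distribution $\nu$ on matchings satisfies
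\[
\KL{\nu K}{\mu}\le\Big(1-\frac1{4\kappa^2}\Big)\KL{\nu}{\mu}+\frac1{200\kappa^2}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Iterating gives $\KL{\nu K^t}{\mu}\le e^{-t/(4\kappa^2)}\log(1/\mu_{\min})+0.02$. Since $4\kappa^2=64\log N$, this is at most $0.03$ when $t=t_0$, the ceiling in the statement. By Pinsker's inequality, any two rows of $K^{t_0}$ are then within total variation distance $1/2$. The largest distance between two rows is submultiplicative, so the rows of $K^{kt_0}$ are within $2^{-k}$ of each other, and hence of $\mu$.
\end{proof}

The proof of Theorem~\ref{thm:contraction} is a dichotomy. Let $I$ be the part of $\KL\nu\mu$ that is visible on the selected paths. \textsc{Refresh} discards $M$ off these paths, so it leaves relative entropy at most $I$. We show that \textsc{Swap} destroys a fraction $\kappa^{-2}$ of $I$, up to small errors. One of the two moves must therefore make progress.

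The claim about \textsc{Swap} comes from counting: the number of paths in $\cP(M,M')$ is a function of $M$ plus a function of $M'$. Roughly speaking, this forces the blue half of a path to be useless for recovering what the red half said about $M$. This is seen most simply in the proof of Theorem~\ref{thm:si}, which is not otherwise needed.

The counting argument is exact when the guide has the same fugacity as $M$. With our guide, the rate at which a path is selected is distorted by a ratio of partition functions. We compensate for the distortion in an exponential martingale, and use the Heilmann--Lieb theorem to show that strongly distorted paths are very rare under $\mu$. A second use of the counting argument controls these paths under an arbitrary $\nu$.

\subsection{Structure of the Paper}

Section~\ref{sec:prelim} collects background. Section~\ref{sec:count} proves the counting identity and Theorem~\ref{thm:si}. Sections~\ref{sec:entropy} and~\ref{sec:exceptional} prove Theorem~\ref{thm:contraction}. Section~\ref{sec:parallel} proves Theorem~\ref{thm:parallel} and its corollaries.

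\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. We write $\phi(u)=u\log u-u+1\ge0$.

\subsection{Relative Entropy}

We write $\KL\nu\mu=\E_\nu\log(d\nu/d\mu)$, and freely use its convexity, the chain rule, and the data processing inequality. We also need two standard variational inequalities.

\begin{fact}\label{fact:dv}
If $Y>0$ and $\E_\mu Y=1$, then $\KL\nu\mu\ge\E_\nu\log Y$. For all $u\ge0$ and real $s$, we have $us\le\phi(u)+e^s-1$.
\end{fact}

\subsection{Jump Processes}

Consider a random sequence of boundedly many jumps $(t_i,P_i)$ in a bounded time interval, with marks $P_i$ from a finite set. Suppose that, given the past, a jump with mark $P$ occurs at time $t$ with bounded intensity $\pi_t(P)$. A function is \emph{predictable} if its value at time $t$ is determined by the jumps before $t$. The following facts are standard; see \cite{Bre81}.

\begin{fact}\label{fact:jump}
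Let $g_t(P)$ be predictable and bounded above and below by positive constants.
\begin{enumerate}
\item $\E\sum_i\log g_{t_i}(P_i)=\E\int\sum_P\pi_t(P)\log g_t(P)\,dt$.
\item The random variable $\prod_i g_{t_i}(P_i)\cdot\exp\big(-\int\sum_P\pi_t(P)(g_t(P)-1)\,dt\big)$ has mean $1$.
\item The process with intensities $\pi_tg_t$ has relative entropy $\E'\int\sum_P\pi_t(P)\phi(g_t(P))\,dt$ with respect to the original process, where $\E'$ is expectation under the new process.
\end{enumerate}
\end{fact}

\subsection{Matching Polynomials}

For $U\subseteq V$ and a matching $M$ of $G[U]$, let $h(M)=|U|-2|M|$ be its number of holes. The set $U$ will be clear from context. Define
\[
Z_U(z)=\sum_{M\text{ matching of }G[U]}w(M)z^{h(M)},\qquad
\mu_{U,x}(M)=\frac{w(M)x^{h(M)}}{Z_U(x)}\quad(x>0).
\]
Thus $\mu=\mu_{V,1}$, and the guide has law $\mu_{V,\sqrt{1+\delta}}$. For a colored path $P$ in $G[U]$, let $w(P)$ be the product of the weights of all its edges, and put $\zeta_P(z)=Z_{U\setminus V(P)}(z)/Z_U(z)$. Then
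\begin{equation}\label{eq:fit}
\mu_{U,x}[P]=w(R(P))\,x^{a(P)}\zeta_P(x),\qquad
\mu_{U,x}[P]\,\mu_{U,x}[\bP]=x^2w(P)\zeta_P(x)^2.
\end{equation}

\begin{theorem}[\cite{HL72}]\label{thm:hl}
All zeros of $Z_U$ lie on the imaginary axis. Consequently the sequence $(m_j)$ is log-concave.
\end{theorem}

\section{The Counting Identity and Spectral Independence}\label{sec:count}

Every hole of $M$ or $M'$ lies on a path of $\cP(M,M')$. Hence
\begin{equation}\label{eq:count}
\sum_{P\in\cP(M,M')}a(P)=h(M),\qquad \sum_{P\in\cP(M,M')}b(P)=h(M'),\qquad
|\cP(M,M')|=\frac{h(M)+h(M')}2 .
\end{equation}

\begin{lemma}[Counting Identity]\label{lem:null}
Let $\nu,\nu'$ be distributions on matchings of $G[U]$. For every matching $A$ of $G[U]$,
\[
\sum_{P:\ A\text{ fits }\bP}\big(\nu[P]-\nu'[P]\big)=\sum_P\nu'[\bP]\big(\nu[P]-\nu'[P]\big).
\]
\end{lemma}
\begin{proof}
The left side is $\E_{M\sim\nu}|\cP(M,A)|-\E_{M\sim\nu'}|\cP(M,A)|$. By \eqref{eq:count} this equals $(\E_\nu h-\E_{\nu'}h)/2$, which does not depend on $A$. The right side is its average over $A\sim\nu'$.
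\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:si}]
Assume $\E_\mu f=0$. Put $F(P)=\E_\mu[f\mid M\text{ fits }P]$ and $\sigma(P)=\mu[P]\mu[\bP]$, and let $M,M'\sim\mu$ be independent. By \eqref{eq:count},
\[
\sum_P\sigma(P)F(P)F(\bP)=\tfrac12\E\big[f(M)f(M')(h(M)+h(M'))\big]=0.
\]
Since $\sigma(P)=\sigma(\bP)$, it follows that
\[
\sum_P\sigma(P)F(P)^2=\tfrac12\sum_P\sigma(P)\big(F(P)-F(\bP)\big)^2.
\]
For each unordered pair $\{P,\bP\}$ with $P\ne\bP$, let $\chi_P=\one[P\in\cP(M,M')]-\one[\bP\in\cP(M,M')]$. Exchanging the colors on one component preserves the probability of $(M,M')$, so these random variables are orthogonal. We have $\E\chi_P^2=2\sigma(P)$ and
\[
\E\big[(f(M)-f(M'))\chi_P\big]=2\sigma(P)\big(F(P)-F(\bP)\big).
\]
Bessel's inequality now gives $\sum_P\sigma(P)(F(P)-F(\bP))^2\le\E(f(M)-f(M'))^2=2\Var_\mu(f)$.
\end{proof}

\section{Entropy Contraction of the Exchange Dynamics}\label{sec:entropy}

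We now prove Theorem~\ref{thm:contraction}, leaving two lemmas to the next section. Fix $0<\delta\le\delta_0$. From \eqref{eq:params} we have $\kappa\ge4$ and $\delta\le1/(24\kappa)$. By continuity we may assume that the density $f=\nu/\mu$ is strictly positive. Write $D=\KL\nu\mu$.

We select the paths gradually. For $0\le t\le\delta$ put
\[
x_t=\sqrt{1-t},\qquad y_t=\sqrt{1+\delta-t},
\]
and note that $1\le y_t/x_t\le(1-\delta)^{-1/2}\le1+\delta$. Draw $M\sim\nu$ and an independent guide $M'\sim\mu_{V,y_0}$. Give each $P\in\cP(M,M')$ an independent clock, which has not rung by time $t$ with probability $x_t^{a(P)}(y_t/y_0)^{b(P)}$. A path is \emph{revealed} when its clock rings. Let $\cH_t$ be the list of colored paths revealed by time $t$, together with their times, and let $\cH=\cH_\delta$.

The paths in $\cH$ are selected exactly as in \textsc{Swap}. Let $A$ be the output of that move. Write $\PP_\nu$ for the law of this experiment and $\PP_\mu$ for its law when $M\sim\mu$, so that $\KL{\PP_\nu}{\PP_\mu}=D$.

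\begin{definition}[Revealed Information]
Let $I$ be the relative entropy of the law of $\cH$ under $\PP_\nu$ with respect to its law under $\PP_\mu$.
\end{definition}

Let $K_{\rm ref}$ and $K_{\rm sw}$ be the transition matrices of the two moves.

\begin{proposition}[Only Revealed Information Survives a Refresh]\label{prop:refresh}
We have $\mu K_{\rm ref}=\mu$ and $\KL{\nu K_{\rm ref}}{\mu}\le I$.
\end{proposition}

\begin{proposition}[A Swap Destroys Revealed Information]\label{prop:swap}
We have $\mu K_{\rm sw}=\mu$ and
\[
\KL{\nu K_{\rm sw}}{\mu}\le D-\frac1{\kappa^2}\Big(I-\frac D2-\frac1{100}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
By convexity, $\KL{\nu K}\mu$ is at most the average of the two bounds. This average is increasing in $I$, and $I\le D$ by data processing. Substituting $I=D$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:refresh}]
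Let $\cS$ be the family of paths selected by \textsc{Refresh}, and let $M_\circ,M'_\circ$ be the restrictions of $M,M'$ to the set $U$ of remaining vertices. By \eqref{eq:count}, the probability that no path in $U$ is selected is $y_0^{-h(M'_\circ)}$. So $(\cS,M_\circ,M'_\circ)$ has probability
\[
\frac{f(M)}{Z_V(1)Z_V(y_0)}\prod_{P\in\cS}w(P)\big(y_0^{b(P)}-1\big)\cdot w(M_\circ)\,w(M'_\circ).
\]
The output consists of $M'_\circ$ and the red edges of $\cS$. When $f\equiv1$ the formula is symmetric in $M_\circ$ and $M'_\circ$, so the output has the same law as $M$. This proves stationarity.

For every $f$, the law of $M'_\circ$ given $\cS$ is $\mu_{U,1}$. The output is therefore obtained from $\cS$ by a channel that does not depend on $f$. Each path is selected by \textsc{Swap} with at least the probability with which \textsc{Refresh} selects it. So $\cS$ can be generated from $\cH$ by independent thinning, again without reference to $f$. Data processing completes the proof.
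\end{proof}

\subsection{The Revealing Process}

Let $U_t$ be the set of vertices not on a path of $\cH_t$. Let $M_t,M'_t,A_t$ be the restrictions of $M,M',A$ to $U_t$, and put $\mu_t=\mu_{U_t,x_t}$. Let $\nu_t$ and $\alpha_t$ be the conditional laws of $M_t$ and $A_t$ given $\cH_t$ under $\PP_\nu$. At time $t$, sums range over colored paths in $G[U_t]$, and $\zeta_P$ refers to $U_t$. At a jump time we use the state just before the jump. Set
\[
c_t(P)=-\frac{d}{dt}\Big(x_t^{a(P)}y_t^{b(P)}\Big)=
\begin{cases}
\frac12\big(\frac{x_t}{y_t}+\frac{y_t}{x_t}\big)&\text{if }a(P)=1,\\
1&\text{otherwise.}
\end{cases}
\]
Our clocks were chosen so that $c_t(P)=c_t(\bP)$. Note also that $1\le c_t(P)\le2$.

\begin{definition}[Distortion]
The \emph{distortion} of $P$ at time $t$ is $r_t(P)=c_t(P)\,\zeta_P(y_t)/\zeta_P(x_t)$. We also put
\[
\sigma_t(P)=\mu_t[P]\mu_t[\bP],\qquad \pi_t(P)=\frac{r_t(P)\sigma_t(P)}{x_t^2},\qquad F_t(P)=\frac{\nu_t[P]}{\mu_t[P]}.
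\]
\end{definition}

\begin{lemma}\label{lem:process}
The revealing process has the following properties.
\begin{enumerate}
\item Under $\PP_\mu$, the matching $A$ has law $\mu$. Conditioned on $A$, the process $\cH_t$ reveals $P$ with intensity
\[
\ell_t(P)=\one[A_t\text{ fits }\bP]\;r_t(P)\,\mu_t[P]/x_t^2 .
\]
\item Under $\PP_\nu$, and given only its own past, $\cH_t$ reveals $P$ with intensity $\pi_t(P)F_t(P)$. Moreover,
\begin{equation}\label{eq:I}
I=\E_\nu\int_0^\delta\sum_P\pi_t(P)\,\phi(F_t(P))\,dt.
\end{equation}
\item For every $t$ we have $\E_\nu\KL{\nu_t}{\mu_t}\le D$ and $\E_\nu\KL{\alpha_t}{\mu_t}\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:count}, the joint density of $\cH_t=((t_i,P_i))_i$, $M_t$ and $M'_t$ under $\PP_\nu$ is
\begin{equation}\label{eq:joint}
\frac{f(M)}{Z_V(1)Z_V(y_0)}\prod_iw(P_i)c_{t_i}(P_i)\cdot w(M_t)x_t^{h(M_t)}\cdot w(M'_t)y_t^{h(M'_t)},
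\end{equation}
where $M=M_t\cup\bigcup_iR(P_i)$. In particular, given $\cH_t$ and $M$, the matching $M'_t$ has law $\mu_{U_t,y_t}$. The clock of an unrevealed component $P$ rings at rate $c_t(P)x_t^{-a(P)}y_t^{-b(P)}$. By \eqref{eq:fit}, the intensity of $P$ given $\cH_t$ and $M$ is therefore
\begin{equation}\label{eq:intensity}
\one[M_t\text{ fits }P]\,\frac{c_t(P)\,\mu_{U_t,y_t}[\bP]}{x_t^{a(P)}y_t^{b(P)}}
=\one[M_t\text{ fits }P]\,\frac{r_t(P)\,\mu_t[\bP]}{x_t^2}.
\end{equation}
Averaging over $M_t\sim\nu_t$ gives $\pi_tF_t$. When $f\equiv1$, \eqref{eq:joint} shows that $M_t$ has conditional law $\mu_t$, so the intensity is $\pi_t$. Fact~\ref{fact:jump}(3) gives \eqref{eq:I}. This proves the second claim.

Take $t=\delta$ and $f\equiv1$ in \eqref{eq:joint}. The density is unchanged when every $P_i$ is replaced by $\overline{P_i}$, and this replacement turns $M$ into $A$. So under $\PP_\mu$, the pair consisting of $A$ and the recolored list $\cH$ has the same law as $(M,\cH)$. Since $r_t(P)=r_t(\bP)$, the first claim follows from \eqref{eq:intensity}.

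This symmetry also shows that, under $\PP_\mu$, both $M_t$ and $A_t$ have conditional law $\mu_t$ given $\cH_t$. The third claim follows from data processing and the chain rule, applied to $(\cH_t,M_t)$ and to $(\cH_t,A_t)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:swap}}

Call $P$ \emph{exceptional} at time $t$ if $r_t(P)\notin[1/\kappa,\kappa]$, and let $\cQ_t$ be the set of exceptional paths. It is closed under $P\mapsto\bP$. Put $\beta=N^{-10}$. We use the following two lemmas.

\begin{lemma}[Exceptional Paths Are Rare]\label{lem:rare}
For every $t\in[0,\delta]$ and every value of $U_t$,
\[
\sum_{P\in\cQ_t}\sigma_t(P)\max\{r_t(P),1/r_t(P)\}^3\le\beta.
\]
\end{lemma}

\begin{lemma}[Rare Paths Cost Entropy]\label{lem:cost}
Let $\gamma=\mu_{U,x}$. Let $\cQ$ be a set of colored paths in $G[U]$, closed under $P\mapsto\bP$, with $\sum_{P\in\cQ}\gamma[P]\gamma[\bP]\le\beta$. Then every distribution $\alpha$ on matchings of $G[U]$ satisfies
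\[
\sum_{P\in\cQ}\alpha[P]\gamma[\bP]\le3\KL\alpha\gamma+3\sqrt{N\beta}.
\]
\end{lemma}

Stationarity is part of Lemma~\ref{lem:process}. For the inequality we construct a test function of $(\cH,A)$. Put $\theta_t(P)=1/(\kappa r_t(P))$, and define the predictable multipliers
\[
g_t(P)=\begin{cases}
1+\theta_t(P)\,(F_t(P)-1)&\text{if }P\notin\cQ_t,\\
1+\min\{1,\theta_t(P)\}\,F_t(P)&\text{if }P\in\cQ_t.
\end{cases}
\]
Outside $\cQ_t$ we have $\kappa^{-2}\le\theta_t\le1$. As $f$ is strictly positive, $g_t$ is bounded above and below by positive constants. Let
\[
C_t=\sum_P\ell_t(P)(g_t(P)-1),\qquad Y=\prod_{(t_i,P_i)\in\cH}g_{t_i}(P_i)\cdot\exp\Big(-\int_0^\delta C_t\,dt\Big).
\]
By Lemma~\ref{lem:process}(1) and Fact~\ref{fact:jump}(2), $\E_\mu[Y\mid A]=1$. Apply Fact~\ref{fact:dv} to $\PP_\nu$ and $\PP_\mu$ with the test function $Y\cdot(\nu K_{\rm sw})(A)/\mu(A)$. With Lemma~\ref{lem:process}(2) and Fact~\ref{fact:jump}(1), this gives
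\begin{equation}\label{eq:gain}
D-\KL{\nu K_{\rm sw}}\mu\ \ge\ \E_\nu\log Y=\E_\nu\int_0^\delta\Big(\sum_P\pi_tF_t\log g_t-C_t\Big)dt.
\end{equation}
Here and below we omit the argument $P$. We bound the integrand in three steps.

\paragraph{The compensator.}
We have $g_t-1\le\theta_t(F_t-1)+\theta_t\one[P\in\cQ_t]$. The factor $\theta_t$ cancels the distortion in $\ell_t$, so
\[
\kappa x_t^2\,C_t\le\sum_{P:\ A_t\text{ fits }\bP}\big(\nu_t[P]-\mu_t[P]\big)+\sum_{P\in\cQ_t:\ A_t\text{ fits }\bP}\mu_t[P].
\]
By Lemma~\ref{lem:null} the first sum does not depend on $A_t$. It equals
\[
\sum_P\mu_t[\bP]\big(\nu_t[P]-\mu_t[P]\big)\le\kappa x_t^2\sum_{P\notin\cQ_t}\pi_t\theta_t(F_t-1)+\sum_{P\in\cQ_t}\nu_t[P]\mu_t[\bP].
\]
Given $\cH_t$, the second sum has conditional expectation $\sum_{P\in\cQ_t}\alpha_t[P]\mu_t[\bP]$, because $\cQ_t$ is closed under recoloring. Lemma~\ref{lem:rare} allows us to apply Lemma~\ref{lem:cost} to both $\nu_t$ and $\alpha_t$. Using Lemma~\ref{lem:process}(3), we obtain
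\begin{equation}\label{eq:comp}
\E_\nu C_t\le\E_\nu\sum_{P\notin\cQ_t}\pi_t\theta_t(F_t-1)+\frac{6D+6\sqrt{N\beta}}{\kappa x_t^2}.
\end{equation}

\paragraph{Ordinary paths.}
If $P\notin\cQ_t$, concavity of the logarithm gives $\log g_t\ge\theta_t\log F_t$. Hence
\begin{equation}\label{eq:good}
F_t\log g_t-\theta_t(F_t-1)\ge\theta_t\,\phi(F_t)\ge\kappa^{-2}\phi(F_t).
\end{equation}

\paragraph{Exceptional paths.}
If $P\in\cQ_t$, put $q=\max\{1,\kappa r_t\}$, so that $g_t\ge F_t/q$. We have $F_t\log F_t\ge\phi(F_t)-1$, and Fact~\ref{fact:dv} gives $2F_t\log q\le\phi(F_t)+q^2$. Therefore $F_t\log g_t\ge\phi(F_t)/2-2q^2$. Since $\kappa^{-2}\le1/2$, Lemma~\ref{lem:rare} yields
\begin{equation}\label{eq:bad}
\sum_{P\in\cQ_t}\pi_tF_t\log g_t\ge\kappa^{-2}\sum_{P\in\cQ_t}\pi_t\phi(F_t)-\frac{2\kappa^2\beta}{x_t^2}.
\end{equation}

Substitute \eqref{eq:comp}, \eqref{eq:good} and \eqref{eq:bad} into \eqref{eq:gain}. By \eqref{eq:I} and $\int_0^\delta x_t^{-2}dt\le2\delta\le1/(12\kappa)$,
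\[
D-\KL{\nu K_{\rm sw}}\mu\ \ge\ \frac1{\kappa^2}\Big(I-\frac D2-\frac{\sqrt{N\beta}}2-\frac{\kappa^3\beta}6\Big).
\]
For $N\ge16$ the last two terms in the bracket total less than $1/100$. This proves Proposition~\ref{prop:swap}. \qed

\section{Bounding the Exceptional Paths}\label{sec:exceptional}

It remains to prove Lemmas~\ref{lem:rare} and~\ref{lem:cost}.

\subsection{Moments of the Distortion: Proof of Lemma~\ref{lem:rare}}

Deleting a long path can change a partition function drastically, so we do not bound the distortion path by path. We bound its high moments.

\begin{lemma}[Moment Bound]\label{lem:moment}
Let $U\subseteq V$, $\delta\le1/10$ and $0<x\le y\le(1+\delta)x$. Put $p=2/(5\delta)$ and $\rho_P=\zeta_P(y)/\zeta_P(x)$. Then
\[
\sum_P\mu_{U,x}[P]\,\mu_{U,x}[\bP]\,\max\{\rho_P,1/\rho_P\}^p\le16|U|.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rare}]
Apply Lemma~\ref{lem:moment} with $x=x_t$ and $y=y_t$. Since $1\le c_t\le2$, we have $\max\{r_t,1/r_t\}\le2\max\{\rho_P,1/\rho_P\}$. In particular $\max\{\rho_P,1/\rho_P\}\ge\kappa/2\ge\sqrt\kappa$ on $\cQ_t$. As $p\ge6$, the sum in question is at most
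\[
8\cdot16N\cdot\kappa^{-(p-3)/2}\le128N\kappa^{-p/4}\le128N^{-99}\le\beta,
\]
where we used $p/4\ge1/(10\delta_0)=100\log N/\log\kappa$.
\end{proof}

Lemma~\ref{lem:moment} follows from a bound at complex arguments.

\begin{lemma}\label{lem:cd}
If $\re z>0$, then $\sum_Pw(P)|\zeta_P(z)|^2\le|U|/(\re z)^2$.
\end{lemma}
\begin{proof}
Multiply the first identity in \eqref{eq:count} by $w(M)z^{h(M)}w(M')\bar z^{h(M')}$, and sum over all pairs of matchings of $G[U]$. This gives
\[
\sum_Pa(P)\,z^{a(P)}\bar z^{b(P)}\,w(P)\,|Z_{U\setminus V(P)}(z)|^2=zZ_U'(z)\,\overline{Z_U(z)}.
\]
Divide by $z|Z_U(z)|^2$, which is nonzero by Theorem~\ref{thm:hl}. The coefficient of $w(P)|\zeta_P(z)|^2$ becomes $0$, $\bar z$ or $2z$ according as $a(P)$ is $0$, $1$ or $2$. Its real part is $a(P)\re z$. Since $a(P)+a(\bP)=2$, taking real parts gives
\[
\re z\cdot\sum_Pw(P)|\zeta_P(z)|^2=\re\frac{Z_U'(z)}{Z_U(z)}=\sum_{\xi}\frac{\re z}{|z-\xi|^2}\le\frac{|U|}{\re z},
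\]
where $\xi$ ranges over the $|U|$ purely imaginary zeros of $Z_U$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
By Theorem~\ref{thm:hl}, the function $u(z)=\log|\zeta_P(z)|^2$ is harmonic on $\re z>0$. Let $\omega$ be the uniform probability measure on the circle $|z-x|=x/2$, and let $k(z)$ be the Poisson kernel of this circle at the point $y$. Then $u(x)=\int u\,d\omega$ and $u(y)=\int uk\,d\omega$. The distance from $y$ to the center is at most $2\delta$ times the radius, so $|k-1|\le4\delta/(1-2\delta)\le5\delta$.

Consequently, for $s=\pm p/2$, the function $1+s(k-1)$ is a probability density with respect to $\omega$, and it is at most $2$. By Jensen's inequality,
\[
\zeta_P(x)^2\rho_P^{2s}=\exp\Big(\int u\cdot\big(1+s(k-1)\big)\,d\omega\Big)\le2\int|\zeta_P(z)|^2\,d\omega(z).
\]
Multiply by $x^2w(P)$ and sum over $P$. On the circle $\re z\ge x/2$, so Lemma~\ref{lem:cd} bounds the right side by $8|U|$. Add the inequalities for the two values of $s$ and use \eqref{eq:fit}.
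\end{proof}

\subsection{The Entropy Cost of Rare Paths: Proof of Lemma~\ref{lem:cost}}

The idea is that a distribution cannot make a rare path common in both of its colorings, and each biased coloring costs a constant amount of entropy.

Put $e(P)=\alpha[P]\gamma[\bP]$. From each pair $\{P,\bP\}\subseteq\cQ$ with $P\ne\bP$, call a member with the larger value of $e$ \emph{heavy} and the other \emph{light}. Call the single-vertex paths in $\cQ$ light as well. A light path satisfies $e(P)\le\sqrt{e(P)e(\bP)}$. Also $\sum_P\alpha[P]\alpha[\bP]\le N$, since this is the expected number of paths formed by two independent samples from $\alpha$. By Cauchy--Schwarz,
\[
\sum_{P\text{ light}}e(P)\le\sum_{P\in\cQ}\sqrt{\alpha[P]\alpha[\bP]}\,\sqrt{\gamma[P]\gamma[\bP]}\le\sqrt{N\beta}.
\]

Let $Y(M,M')$ be the product, over the paths in $\cQ\cap\cP(M,M')$ that have at least one edge, of $3/2$ for a heavy path and $1/2$ for a light one. Under $\gamma\otimes\gamma$, and given the uncolored superposition, the colorings of these paths are independent and uniform. So $Y$ has mean $1$. Fact~\ref{fact:dv} gives
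\[
\KL\alpha\gamma=\KL{\alpha\otimes\gamma}{\gamma\otimes\gamma}\ge\log\tfrac32\sum_{P\text{ heavy}}e(P)-\log2\sum_{P\text{ light}}e(P).
\]
Hence the heavy paths contribute at most $3\KL\alpha\gamma+2\sqrt{N\beta}$. Adding the light paths proves the lemma. \qed

\section{The Parallel Algorithm}\label{sec:parallel}

\begin{proof}[Proof of Theorem~\ref{thm:parallel}]
First delete all edges of weight less than $N^{-4}$. An edge $e$ is present with probability at most $w_e$, so this changes the distribution by at most $N^{-2}\le\epsilon/4$ in total variation. If no edge remains, output the empty matching.

Let $\delta\in(\delta_0/2,\delta_0]$ be a power of two, and put
\[
L=\Big\lceil\frac{4\log N}{\log(1+\delta)}\Big\rceil=O\Big(\frac{\log^2N}{\log\log N}\Big),\qquad
w^{(j)}=(1+\delta)^{j-L}w\quad(0\le j\le L).
\]
All these weights lie in $[N^{-9},N]$, so $\log(1/\mu_{\min})=O(N\log N)$ at every level. By Theorem~\ref{thm:main}, there is a $t_0=O(\log^2N)$ such that $m=kt_0$ steps of the exchange dynamics give error at most $2^{-k}$ at every level. Define the samplers recursively.
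\begin{enumerate}
\item $\textsc{Sample}(0)$ makes $k$ trials in parallel. Each trial includes every edge $e$ independently with probability $w^{(0)}_e/(1+w^{(0)}_e)$. It returns the first trial that is a matching, or the empty matching if there is none.
\item For $j\ge1$, $\textsc{Sample}(j)$ makes $m$ independent calls to $\textsc{Sample}(j-1)$ in parallel. It then runs $m$ steps of the exchange dynamics from the empty matching, using the returned matchings as guides.
\end{enumerate}

Let $\epsilon_j$ be the total variation distance between the output of $\textsc{Sample}(j)$ and $\mu_{w^{(j)}}$. A trial at level $0$ that is a matching has exactly the right law. Each trial is empty with probability at least $1/2$, because $w^{(0)}_e\le N^{-3}$. Thus $\epsilon_0\le2^{-k}$. Replacing the guides by exact samples shows that $\epsilon_j\le m\epsilon_{j-1}+2^{-k}$. Hence $\epsilon_L\le(m+1)^L2^{-k}$. Take $k=\lceil C\log^2N\rceil$. Then $L\log(m+1)=O((1+\log C)\log^2N)$, so $\epsilon_L\le\epsilon/4$ for a sufficiently large constant $C$.

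One step of the dynamics requires finding the components of a graph of maximum degree two, inspecting the ends of each path, and tossing one coin per path. Pointer jumping does this in time $O(\log N)$. The total time is $O(Lm\log N)=O(\log^7N)$, and the number of processors is $(m+1)^LN^{O(1)}=N^{O(\log N)}$. The algorithm tosses $N^{O(\log N)}$ coins. Computing their biases in advance to $O(\log^2N)$ bits therefore adds error at most $\epsilon/4$. This proves the first claim.

For the second claim we use the usual telescoping product \cite{JS89}. Let $\Xi(s)=\sum_Ms^{|M|}w(M)$, with the original weights, and let $s_i=(1-1/n)^i$. For some $T=O(n\log N)$ we have $1\le\Xi(s_T)\le\exp(s_T\sum_ew_e)\le1+\epsilon/10$. Each ratio $\Xi(s_{i+1})/\Xi(s_i)$ is the expectation of $(1-1/n)^{|M|}\in[1/2,1]$ under $\mu_{s_iw}$. By Hoeffding's inequality, $N^{O(1)}$ samples of accuracy $N^{-O(1)}$ estimate all these ratios to relative error $\epsilon/(10T)$ with probability at least $3/4$. Draw the samples in parallel, using the first claim with $N^{O(1)}$ in place of $N$, and return the reciprocal of the product of the estimates.
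\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perfect}]
Give every edge weight $2N$. By log-concavity, $m_{n/2-j}\le N^jm_{n/2}$ for all $j$. So a sample from $\mu$ is perfect with probability $q\ge1/2$, and in that case it is uniform. To sample, draw $O(\log N)$ matchings in parallel with accuracy $N^{-3}$ and return the first perfect one. To count, use $m_{n/2}=q\,(2N)^{-n/2}\sum_Mw(M)$ and estimate $q$ by sampling.
\end{proof}

For Corollary~\ref{cor:circuit} we rescale the vertices, so that perfect matchings become likely while all weights stay small.

\begin{lemma}[Vertex Scaling]\label{lem:scaling}
Let $G$ be bipartite with a perfect matching. There are numbers $s_v>0$ such that the weights $w_{uv}=s_us_v$ are at most $16n^2$, and a sample from $\mu_w$ is perfect with probability at least $1/2$.
\end{lemma}
\begin{proof}
Let $p=1/(3n)$, and for $\psi\in\mathbb R^V$ put
\[
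\Phi(\psi)=\log\sum_M\exp\Big(\sum_{v\text{ hole of }M}\psi_v\Big)-p\sum_v\psi_v.
\]
A perfect matching and the empty matching show that the logarithm is at least $\max\{0,\sum_v\psi_v\}$, so $\Phi\ge0$. A smooth function that is bounded below has points of arbitrarily small gradient. Choose $\psi$ with $\|\nabla\Phi(\psi)\|_\infty\le1/(12n)$, and set $s_v=e^{-\psi_v}$. The probability under $\mu_w$ that $v$ is a hole is $p_v=p+\partial_v\Phi(\psi)\in[1/(4n),1/(2n)]$. A union bound shows that the matching is perfect with probability at least $1/2$.

Fix an edge $uv$, and write $Z_U$ for $Z_U(1)$. We claim that $Z_{V-u}Z_{V-v}\le Z_VZ_{V-u-v}$. Take matchings $M$ missing $u$ and $M'$ missing $v$. The path of $\cP(M,M')$ that starts at $u$ cannot contain $v$. Otherwise it would end at $v$ after an even number of edges, although $u$ and $v$ are on opposite sides. Exchanging the colors on this path gives a pair whose second matching misses both $u$ and $v$. This map is injective and preserves weight, which proves the claim. Therefore
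\[
1\ge\Pr[uv\in M]=w_{uv}\frac{Z_{V-u-v}}{Z_V}\ge w_{uv}\,p_up_v\ge\frac{w_{uv}}{16n^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuit}]
Under the weights of Lemma~\ref{lem:scaling}, all perfect matchings have the same weight. The weights enter our sampler only through the deleted edges and the coin biases at level $0$, which we build into the circuit. Run $O(\log N)$ copies with accuracy $N^{-3}$ and return the first perfect matching. The standard simulation of a PRAM by circuits gives the stated size and depth.
\end{proof}

\section{Conclusion and Open Problems}

We have shown that the monomer-dimer model is spectrally independent at every fugacity when it is observed along alternating paths. The entropy version of this fact lets us increase the fugacity by a factor $1+\Omega(1/\log n)$ in polylogarithmically many rounds. As a result, the sampling and counting problems for matchings solved in \cite{JS89} for all graphs, and for perfect matchings under their ratio condition, have polylogarithmic parallel time.

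The main question left open is whether polynomially many processors suffice. Our recursion has $O(\log^2n/\log\log n)$ levels, and each uses polylogarithmically many independent guides. A proof that guides can be shared, or returned to the level they came from, would remove this cost.

A second question is whether the scaling in Lemma~\ref{lem:scaling} can be computed in polylogarithmic time. This would make Corollary~\ref{cor:circuit} uniform, and would approximate the permanent of every $0/1$ matrix in parallel. Finally, the identity \eqref{eq:count} is special to matchings. It would be interesting to find a substitute for the hardcore model on general claw-free graphs, where two independent sets also differ along paths and cycles.

\end{document}
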